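\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\tE}{\widetilde{E}}
\DeclareMathOperator{\fr}{fr}

\begin{document}

\title[Cosmetic crossing conjecture and free Seifert surfaces]{Cosmetic crossing conjecture for knots with a free non-singular Seifert surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the cosmetic crossing conjecture for every knot that bounds a free Seifert surface with non-singular Seifert matrix. In particular, it holds whenever Seifert's algorithm, applied to some diagram, gives a surface whose genus is half the degree of the Alexander polynomial. This includes all homogeneous knots.
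\end{abstract}

\maketitle

\section{Introduction}

A crossing change on an oriented knot $K\subset S^3$ is a $\pm1$ surgery on a \emph{crossing circle} $c$, the boundary of a disk $D$ that meets $K$ twice with opposite signs. It is \emph{nugatory} if $c$ bounds a disk in $S^3\setminus K$. It is \emph{cosmetic} if it is not nugatory and the resulting knot is isotopic to $K$. The following is Lin's problem \cite[Problem 1.58]{ki}.

\begin{conjecture}[Cosmetic crossing conjecture]
No knot in $S^3$ admits a cosmetic crossing change.
\end{conjecture}

Building on work of Balm--Friedl--Kalfagianni--Powell \cite{bfkp}, Ito used the 2-loop polynomial to prove the following.

\begin{theorem}\cite{ito}\label{theorem:ito}
A genus one knot with $\Delta_K(t)\neq1$ admits no cosmetic crossing change.
\end{theorem}

Call a Seifert surface \emph{non-singular} if its Seifert matrix has non-zero determinant, that is, if twice its genus equals the degree (span) of $\Delta_K(t)$. Theorem \ref{theorem:ito} concerns the knots with a non-singular Seifert surface of genus one. A Seifert surface is \emph{free} if its complement has free fundamental group. Our main result treats free non-singular surfaces of arbitrary genus.

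\begin{theorem}\label{theorem:main}
A knot that bounds a free non-singular Seifert surface admits no cosmetic crossing change.
\end{theorem}

The hypothesis can often be read off from a diagram.

\begin{corollary}\label{corollary:main}
The cosmetic crossing conjecture holds for the following knots.
\begin{enumerate}
\item Knots having a diagram with $n$ crossings and $s$ Seifert circles such that $\deg\Delta_K(t)=n-s+1$. These include all homogeneous knots.
\item Knots bounding an iterated Murasugi sum of fiber surfaces and canonical surfaces of homogeneous diagrams.
\item Knots with $\deg\Delta_K(t)=2g(K)$ whose exterior contains no closed essential surface.
\item Pretzel knots $P(p_1,\dots,p_{2g+1})$ with all $p_i$ odd and $\prod(p_i+1)\neq\prod(p_i-1)$.
\end{enumerate}
\end{corollary}

The conjecture is known for the unknot \cite{st}, 2-bridge knots \cite{tor}, fibered knots \cite{kal} and certain satellites \cite{bk}. Recently Lee \cite{lee}, completing work of Lidman--Moore \cite{lm}, proved it for knots whose double branched covering is an L-space, and hence for alternating knots. Theorem \ref{theorem:main} contains both the fibered case and the alternating case, and it makes no assumption on branched coverings. It does not settle the whole conjecture; for instance, it does not apply to non-trivial knots with $\Delta_K(t)=1$.

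The proof has two parts. By extending Lee's correction term argument to finite coverings, we show that a cosmetic crossing circle is trivial in every finite $p$-group quotient of the commutator subgroup of the knot group. This would suffice if the free Seifert surface were disjoint from $c$. In general it is not, and the minimum genus surfaces that avoid $c$ need not be free. The second part overcomes this difficulty. We intersect a Seifert surface of the knot before the crossing change with one of the knot after it, and show that one of the two can be moved off $c$.

\section{Cosmetic crossing and minimum genus Seifert surfaces}\label{section:seifert}

Let $E$ be the exterior of $K$, let $\tE$ be its infinite cyclic covering, and let $G=\pi_1\tE$. Except in Section \ref{section:correction}, we assume that $K$ has genus $g\geq1$ and $\deg\Delta_K(t)=2g$. We fix a prime $p$ not dividing the leading coefficient of $\Delta_K(t)$. Complements of Seifert surfaces of such knots were studied as homology products in \cite{gs}.

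Consider compact, connected, orientable surfaces properly embedded in $\tE$ and bounded by a lift of a longitude. Since $H_2(\tE)=0$, they are all homologous relative to $\partial\tE$, and each divides $\tE$ into a \emph{lower} and an \emph{upper} side. We call such a surface a \emph{level surface} if it has genus $g$. The region between two disjoint level surfaces is a \emph{layer}.

\begin{lemma}\label{lemma:homology}
Every surface as above has genus at least $g$. The inclusion into $\tE$ of a level surface, of either of its sides, or of a layer, induces an isomorphism on $H_*(-;\F_p)$.
\end{lemma}

\begin{proof}
A lift of a minimum genus Seifert surface induces an isomorphism, because its Seifert matrix is invertible modulo $p$. Hence $H^1(\tE,\partial\tE;\F_p)$ has dimension $2g$, and the cup product evaluated on the common homology class of our surfaces is non-degenerate. So this group injects into $H^1(S,\partial S;\F_p)$ for every such surface $S$. This gives the genus bound and the assertion for level surfaces. The other assertions follow by excision.
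\end{proof}

For a group $\pi$, put $\pi_{[1]}=\pi$ and $\pi_{[j+1]}=[\pi,\pi_{[j]}]\pi_{[j]}^p$. By Stallings' theorem \cite{sta}, an $\F_p$-homology equivalence induces isomorphisms on all the quotients $\pi/\pi_{[j]}$. Since free groups are residually $p$, level surfaces are $\pi_1$-injective, and therefore so are layers.

A layer is \emph{trivial} if its bottom surface carries its fundamental group; it is then a product \cite[Chapter 10]{hem}. A non-trivial layer is \emph{prime} if no level surface divides it into two non-trivial layers. By Haken finiteness, every non-trivial layer is a stack of prime layers. We use the same words when the surfaces touch without crossing, after pushing them slightly apart.

\begin{lemma}\label{lemma:push}
Let $S$ and $S'$ be level surfaces with a common subsurface $R$, and assume that $S'$ lies in the closed upper side of $S$. Then there is a homeomorphism $S\to S'$ which is the identity on $R$.
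\end{lemma}

\begin{proof}
Push $S'$ upward so that $S\cap S'=R$. By Lemma \ref{lemma:homology} and excision, each component $X$ of the region between $S$ and $S'$ satisfies
\begin{equation}\label{eqn:product}
H_*(X,X\cap S;\F_p)=H_*(X,X\cap S';\F_p)=0.
\end{equation}
So $X\cap S$ and $X\cap S'$ are connected and have the same Euler characteristic. They meet $R$ in the same circles, and both or neither meet $\partial\tE$. Hence they are homeomorphic relative to these circles.
\end{proof}

Now suppose that surgery on $c=\partial D$ is a cosmetic crossing change, producing $K'$. By a consequence of Gabai's work \cite[Section 2]{bfkp}, $K$ has a genus $g$ Seifert surface $S$ which is disjoint from $c$ and meets $D$ in a single arc.

Let $M\subset E$ be a region between two disjoint genus $g$ Seifert surfaces, and let $\gamma$ be the core of the annulus $M\cap\partial E$. We call $M$ a \emph{block} if $c$ lies in its interior and is parallel in $M$, through an annulus inducing the zero framing of $c$, to a curve $c_0\subset\partial M$ that crosses $\gamma$ exactly twice. The manifold obtained by cutting $E$ along $S$ is a block.

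A block lifts to a layer. We shrink the annulus $M\cap\partial E$ to $\gamma$, so that $\gamma$ divides $\partial M$ into the bottom $R_-$ and the top $R_+$. The two Seifert surfaces survive the surgery as genus $g$ Seifert surfaces of $K'$. Surgery on $c$ gives back the manifold $M$, but replaces $\gamma$ by its image $\gamma'$ under a Dehn twist along $c_0$. Thus \emph{the same manifold $M$ is also a layer for $K'$}, with bottom $R'_-$ and top $R'_+$ divided by $\gamma'$. The notion of a block is symmetric in $K$ and $K'$.

We fix the position of $\gamma'$ as follows. Identify a neighborhood of $c_0$ with $(\mathbb{R}/\Z)\times[0,1]$, with $c_0$ at height $\frac12$, so that $\gamma$ appears as the arcs $(0,s),(\frac12,s)$ and $\gamma'$ as the arcs $(s,s),(s+\frac12,s)$. These cross at two points $q_1,q_2\in c_0$. Outside the annulus, $\gamma$ and $\gamma'$ share two arcs, and after a perturbation they cross once along each of these. Then:
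\begin{itemize}
\item $\gamma\cap\gamma'$ consists of four points. The points $q_1,q_2$ have one sign and the other two have the opposite sign.
\item $R_\pm\cap R'_\pm$ is homeomorphic to $R_\pm$ cut along an arc, so it has Euler characteristic $2-2g$.
\item $c_0=a\cup b$, where $a\subset R_-\cap R'_+$ and $b\subset R_+\cap R'_-$ are arcs from $q_1$ to $q_2$.
\end{itemize}

\section{Prime layers and free Seifert surfaces}

The next proposition is close to the theorem of Agol--Zhang \cite{az} that the guts of a knot do not depend on the chosen Seifert surfaces. We also need to control the product pieces, so we give a direct proof.

\begin{proposition}\label{proposition:prime}
Assume that $K$ has a free Seifert surface of genus $g$. If a prime layer $A$ embeds in $S^3$, then $\pi_1A$ is free.
\end{proposition}

\begin{proof}
Let $F_k$ $(k\in\Z)$ be the lifts of the free surface, and let $J_k$ be the layer between $F_k$ and $F_{k+1}$, so that $\pi_1J_k$ is free. Let $S$ and $S^+$ be the bottom and the top of $A$. Isotope $A$ so that $S\cup S^+$ meets $\bigcup F_k$ transversely in circles, as few as possible. Then all the circles are essential.

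In each of two cases we will find a level surface $T$ and a connected submanifold $X$ of some $J_k$ with the following properties: $R=T\cap X$ is a connected essential subsurface of $T$, pushing $T$ across $X$ gives a level surface, and
\begin{equation}\label{eqn:TX}
\pi_1A\cong\pi_1(T\cup X).
\end{equation}
If $R$ is an annulus, this finishes the proof. Indeed, $X$ is $\pi_1$-injective in $\tE$, so $\pi_1X$ is free, and it is infinite cyclic by (\ref{eqn:product}). Hence $\pi_1A$ is obtained from $\pi_1T$ by adjoining an $m$-th root to the core of $R$. If the core is non-separating, it belongs to a basis of $\pi_1T$, and the result is free. If it is separating, then $m=1$ because $H_1(A)$ is torsion-free.

\emph{Case 1: some component of $A\cap\bigcup F_k$ is an annulus with both ends on $S$, or both on $S^+$.} Say they are on $S$. Since $H_2(A,S;\F_p)=0$, the annulus cuts off a region $X\subset A$ disjoint from $S^+$. Replacing $R=X\cap S$ by the annulus cannot lower the genus of $S$, so $R$ is an annulus.

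By (\ref{eqn:product}), $\pi_1X$ has abelian image in each $G/G_{[j]}$, whereas $\pi_1F_k$ injects into $\prod_jG/G_{[j]}$. So all components of $X\cap\bigcup F_k$ are annuli with both ends on $S$. Taking an innermost one, we may assume that $X\subset J_k$. If $\pi_1R\to\pi_1X$ were onto, an isotopy across $X$ would remove two intersection circles. So it is not onto, and primeness gives (\ref{eqn:TX}) with $T=S$.

\emph{Case 2: there is no such annulus.} Let $U,U^+,V_k$ be the lower sides of $S,S^+,F_k$. We use the sets
\[ U\cup V_k,\qquad (U\cup V_k)\cap U^+,\qquad (U\cup V_k)\cap V_{k+1}. \]
The frontier of any union or intersection formed in this way has one boundary circle and no sphere component, so its Euler characteristic is at most $1-2g$. Replacing two sets with transverse frontiers by their union and intersection preserves the sum of these Euler characteristics. Hence equality always holds. So each frontier consists of a level surface and possibly some tori made of annular pieces. The tori bound compact regions, so an inclusion between two of our sets gives an inclusion between the lower sides of their level surfaces.

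We claim that the frontier $T_k$ of $(U\cup V_k)\cap U^+$ contains no torus. Such a torus would be a cyclic chain of annuli of $F_k$ running from $S$ to $S^+$, joined alternately by annuli of $S$ lying above $F_k$ and annuli of $S^+$ lying below $F_k$. An annulus of $S^+$ and its two neighbors form an annulus with both ends on $S$. As in Case 1, these ends cobound an annulus in $S$, and it leaves both of them on the lower side of $F_k$. So the circles of the chain on $S$ are joined cyclically by annuli in $S$, with consecutive annuli on opposite sides of their common circle. This gives an immersion of a torus in $S$, which is impossible.

Thus the $T_k$ form an ascending sequence of level surfaces from $S$ to $S^+$. By primeness there is $k$ such that the parts of $A$ below $T_k$ and above $T_{k+1}$ are trivial. The region between $T_k$ and $T_{k+1}$ is $A\cap J_k$, and its components satisfy (\ref{eqn:product}). Exactly one component $X$ has the property that $\pi_1(X\cap T_k)\to\pi_1X$ is not onto: if there were two, pushing $T_k$ across one of them would contradict primeness. This gives (\ref{eqn:TX}) with $T=T_k$.

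It remains to treat the case $\chi(R)<0$. The connected surface $R$ lies in the frontiers of $U\cup V_k$ and $(U\cup V_k)\cap V_{k+1}$, and not in a torus. So it lies in their respective level surfaces $T'$ and $T''$. Both $T$ and $T''$ lie in the closed lower side of $T'$. By Lemma \ref{lemma:push}, there is a homeomorphism $T\to T''$ fixing $R$, so $\pi_1A\cong\pi_1(T''\cup X)$. Now $T''\cup X$ is a deformation retract of a layer and is contained in $J_k$. Hence its fundamental group embeds in the free group $\pi_1J_k$.
\end{proof}

\section{Correction terms and finite $p$-quotients}\label{section:correction}

In this section the knot $K$ and the prime $p$ are arbitrary. Behrens--Golla associate a rational number $\delta(Y,\mathfrak t)$ to each closed connected oriented 3-manifold $Y$ with a torsion spin$^c$ structure $\mathfrak t$.

\begin{theorem}\cite[Theorem 4.1]{bg}\label{theorem:bg}
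Let $(W,\mathfrak s)$ be a negative semidefinite spin$^c$ cobordism between torsion spin$^c$ 3-manifolds $(Y,\mathfrak t)$ and $(Y',\mathfrak t')$. If $H_1(Y;\Q)\to H_1(W;\Q)$ is injective, then
\[ c_1(\mathfrak s)^2+b_2^-(W)\leq\delta(Y',\mathfrak t')-\delta(Y,\mathfrak t). \]
\end{theorem}

The first step of the next proof is Lee's argument \cite{lee}, adapted to links and to positive first Betti number.

\begin{proposition}\label{proposition:surgery}
Let $W$ be a cobordism from $Y$ to $Y'$ consisting of $n$ 2-handles. Assume that the cores lift to classes $h_1,\dots,h_n\in H_2(W;\Q)$ with $h_a\cdot h_b=-\delta_{ab}$, and that $Y'$ is orientation-preservingly homeomorphic to $Y$. Then the attaching circles are trivial in every finite $p$-group quotient of $\pi_1Y$.
\end{proposition}

\begin{proof}
\emph{Step 1: the attaching circles are null-homologous.} The radical of the intersection form is $H_2(Y;\Q)$, and it equals $H_2(Y';\Q)$ because $b_1(Y)=b_1(Y')$. Consider the spin$^c$ structures $\mathfrak s$ on $W$ whose first Chern class vanishes on the radical, and put $\lambda_a=\langle c_1(\mathfrak s),h_a\rangle$. Then $c_1(\mathfrak s)^2=-\sum\lambda_a^2$.

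The standard generators of $H^2(W,Y)$ change one $\lambda_a$ by $\pm2$ and fix the others. The same holds for $H^2(W,Y')$. Hence the structures with all $\lambda_a\in(-1,1]$ restrict bijectively to the torsion spin$^c$ structures at either end. Summing Theorem \ref{theorem:bg} over them gives
\[ \sum_{\mathfrak s}\sum_a(1-\lambda_a^2)\leq0. \]
So $\lambda_a$ is always an odd integer. It follows that every class in $H^2(W;\Z)$ that vanishes on $H_2(Y)$ takes integer values on the $h_a$. Therefore the finite index subgroup $H_2(W)/H_2(Y)$ of $H_2(W,Y)$ is the whole group, as required. From now on we take the $h_a$ to be integral classes.

\emph{Step 2.} For a space $X$ write $Q_j(X)=\pi_1X/(\pi_1X)_{[j]}$. The maps $Q_j(Y)\to Q_j(W)\leftarrow Q_j(Y')$ are surjections of finite groups, and the two outer groups have the same order. We show by induction that the maps are isomorphisms, which proves the proposition. Step 1 gives the case $j=2$. Suppose that they are isomorphisms for $j$ but not for $j+1$, and put $Q=Q_j(Y)$.

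Stack $N$ copies of $W$ to form $W_N$. There is a homomorphism $\pi_1W_N\to Q$ which identifies $Q$ with $Q_j$ of each copy of $Y$ and of $W$. For such a copy $X$, the five-term exact sequence shows that
\[ \mathcal K(X)=\ker\bigl(H^2(Q;\F_p)\to H^2(X;\F_p)\bigr) \]
has order $|Q_{j+1}(X)|/|Q|$.

Let $e_1,\dots,e_{nN}\in H^2(W_N;\Z)$ be the Poincar\'e duals of the copies of the $h_a$. They vanish on every copy of $Y$. With any coefficients, they span the kernel of restriction to the first copy $Y_0$. So each $\eta\in\mathcal K:=\mathcal K(Y_0)$ pulls back to $\sum\varepsilon_ae_a$ modulo $p$, with $0\leq\varepsilon_a<p$. By comparing orders, $\mathcal K(X)=\mathcal K$ for every copy $X$ of $Y$, while $\mathcal K(X)\subsetneq\mathcal K$ for every copy $X$ of $W$. By the pigeonhole principle, we can choose $\eta$ so that at least $N/|\mathcal K|$ of the $\varepsilon_a$ are non-zero.

Let $\rho:\widetilde W_N\to W_N$ be the covering with group $Q$. Both of its ends are the characteristic covering $\widetilde Y$ of $Y$, which does not depend on $N$. Gluing the ends of $W_N$ gives a closed manifold of signature $-nN$, and a lift of the gluing map gives a $|Q|$-fold covering of it. By multiplicativity and Novikov additivity, $\sigma(\widetilde W_N)=-|Q|nN$. Since $\widetilde W_N$ consists of $|Q|nN$ 2-handles, it is negative semidefinite with $b_2^-=|Q|nN$, and $H_1(\widetilde Y;\Q)$ injects into $H_1(\widetilde W_N;\Q)$.

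The class $\eta$ vanishes on $\widetilde W_N$, so $\rho^*(\sum\varepsilon_ae_a)=pu$ for an integral class $u$. Since $\sum e_a$ is characteristic, $\xi=\rho^*(\sum e_a)-2u$ is the first Chern class of a spin$^c$ structure. It is torsion on the boundary, and
\[ \xi^2+b_2^-(\widetilde W_N)=|Q|\sum_a\Bigl(1-\Bigl(1-\frac{2\varepsilon_a}{p}\Bigr)^2\Bigr)\geq\frac{|Q|N}{|\mathcal K|}\cdot\frac{4(p-1)}{p^2}. \]
By Theorem \ref{theorem:bg}, the left side is bounded independently of $N$. This is a contradiction.
\end{proof}

\begin{proposition}\label{proposition:nilpotent}
If the crossing change along $c$ preserves $K$, then $c\in G_{[j]}$ for every prime $p$ and every $j$.
\end{proposition}

\begin{proof}
Taking mirror images if necessary, we assume that the surgery coefficient is $-1$. Let $\tilde c\subset\tE$ be a lift of $c$, and let $\ell(t)\in\Q(t)$ be its equivariant linking number with its zero-framed push-off. Modulo torsion, the longitude of $\tilde c$ is $\ell(t)$ times its meridian in the homology of the complement of all the lifts. Comparing the two fillings gives $\Delta_{K'}(t)\doteq(1-\ell(t))\Delta_K(t)$. Since $\ell(t)=\ell(t^{-1})$ and $\ell(1)=0$, we get $\ell(t)=0$.

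Let $I\subset\Z[t^{\pm1}]$ be the annihilator of $[\tilde c]\in\mathcal A=H_1(\tE)$. Call $k$ \emph{good} if some $f\in I$ is coprime to $t^k-1$ over $\Q$. For good $k$, a chain bounded by $f\tilde c$ has zero intersection number with every lift of the push-off. Project it to the $k$-fold cyclic covering $E_k$ of $E$, and invert $f$ in $\Q[t]/(t^k-1)$. We see that the $k$ lifts of $c$ are rationally null-homologous, with surgery linking matrix minus the identity. So Proposition \ref{proposition:surgery} applies to these lifts in the filling of $E_k$ along either the meridian or the longitude.

We claim that $[\tilde c]=0$. Otherwise choose a maximal ideal $\mathfrak m\supset I$ such that the order $k$ of $t$ in the finite field $\Z[t^{\pm1}]/\mathfrak m$ is as small as possible. If $k$ were not good, then $I$ would be contained in the ideal of a cyclotomic polynomial $\Phi_m$ with $m\mid k$. Here $m>1$, since $\Delta_K\in I$. For a prime $r\mid m$, a maximal ideal containing $r$ and $\Phi_m$ would then give a smaller order. So $k$ is good.

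Let $r$ now be the characteristic of the residue field of $\mathfrak m$. The element $t^k$ acts unipotently on the finite $r$-group $\mathcal A/\mathfrak m^i\mathcal A$. Hence the fundamental group of the longitudinal filling of $E_k$ maps onto a finite $r$-group $(\mathcal A/\mathfrak m^i\mathcal A)\rtimes\Z/r^s$. Proposition \ref{proposition:surgery} gives $[\tilde c]\in\bigcap_i\mathfrak m^i\mathcal A$. By Krull's intersection theorem, $I$ meets $1+\mathfrak m$. This contradicts $I\subset\mathfrak m$ and proves the claim.

Thus every $k$ is good. Since $H_1(G;\F_p)$ is finite, $G/G_{[j]}$ is a finite $p$-group. Choose $k$ so that the $k$-th power of a meridian acts trivially on it. Then $G\to G/G_{[j]}$ factors through the fundamental group of the meridional filling of $E_k$, and Proposition \ref{proposition:surgery} gives $c\in G_{[j]}$.
\end{proof}

\section{Constraint on Seifert surfaces across a cosmetic crossing}

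We return to the setting of Section \ref{section:seifert}. Let $M$ be a block for a cosmetic crossing change. Since $M\subset S^3$ has connected boundary, $H_1(M)$ is free abelian and $H_2(M)=0$. By \cite{sta}, the lower central quotients $N_j$ of $\pi_1M$ are free nilpotent groups.

Let $\Gamma$ be the image of $\pi_1M$ in $\varprojlim N_j$. Each $N_j$ is residually $p$, so $\Gamma$ is also the image of $\pi_1M$ in its pro-$p$ completion. By Lemma \ref{lemma:homology}, Stallings' theorem and Proposition \ref{proposition:nilpotent}, we have:
\begin{itemize}
\item $c_0$ is trivial in $\Gamma$.
\item The fundamental group of a level surface in $M$, for $K$ or for $K'$, injects into $\Gamma$. So does the fundamental group of a layer in $M$, provided that it is free.
\end{itemize}

\begin{remark*}
In particular $c$ is null-homologous in the complement of $S$, so the arc $D\cap S$ separates $S$. In genus one such an arc is inessential. This recovers Theorem \ref{theorem:ito}, with no assumption of freeness.
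\end{remark*}

We will use a division ring of series, following a construction that goes back to Eizenbud--Lichtman \cite{el}. Order the successive quotients of the lower central series. This gives compatible lexicographic bi-orderings of $\Gamma$ and the $N_j$, and hence the Malcev--Neumann division rings $\Q((\Gamma))$ and $\D_j=\Q((N_j))$ of series with well-ordered support.

The series in $\Q((\Gamma))$ whose support has finite fibers over $N_j$ form a subring $\mathcal R_j$. It is contained in $\mathcal R_{j+1}$ and maps homomorphically to $\D_j$. Put $\D=\bigcup_j\mathcal R_j$. If $0\neq x\in\D$, then for large $j$ the least element of the support of $x$ is alone in its fiber, so the geometric series for $x^{-1}$ lies in $\mathcal R_j$. Thus $\D$ is a division ring. By Gaussian elimination, a matrix over $\Q\Gamma$ has the same rank over $\D$ as over $\D_j$ for all large $j$. For a subgroup $\Lambda\subset\Gamma$, the elements of $\D$ supported in $\Lambda$ form a division ring $\D_\Lambda$, and
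\begin{equation}\label{eqn:support}
\D_\Lambda\cap\Gamma=\Lambda.
\end{equation}

Let $\widehat M$ be the covering of $M$ with group $\Gamma$. For a subcomplex $X\subset M$ with preimage $\widehat X$, define $H_*(X;\D)$ by the chain complex $\D\otimes_{\Z\Gamma}C_*(\widehat X)$.

\begin{lemma}\label{lemma:D}
If a pair of subcomplexes of $M$ has zero rational homology, then it has zero homology over $\D$. A lift of $c_0$ represents zero in $H_1(M;\D)$.
\end{lemma}

\begin{proof}
Both assertions concern ranks of matrices, so it suffices to prove them over each $\D_j$, or over the Ore field of fractions of $\Q N_j$. There the first assertion is \cite[Proposition 2.10]{cot}: a finite free complex over the rational group ring of a poly-torsion-free-abelian group is acyclic over the field of fractions if its augmentation is acyclic.

For the second, let $\mathcal M=H_1(M,*;\Q N_j)$, let $\mathcal M_0$ be the free module $H_1(R_-,*;\Q N_j)$, and let $J$ be the augmentation ideal. The pair $(M,R_-)$ is acyclic over $\Q N_j/J^i$, so $\mathcal M_0/J^i\mathcal M_0\cong\mathcal M/J^i\mathcal M$. Since $c_0$ lies in every term of the lower central series, $[c_0]\in\bigcap_iJ^i\mathcal M$. By the first assertion, $u[c_0]$ is the image of some $m\in\mathcal M_0$ for a non-zero $u\in\Q N_j$. Then $m\in\bigcap_iJ^i\mathcal M_0$. This intersection is zero because $N_j$ is torsion-free nilpotent \cite{jen}. Hence $u[c_0]=0$.
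\end{proof}

Let $F\subset M$ be a level surface for $K$ with $\partial F=\gamma$, dividing $M$ into $A\supset R_-$ and $B\supset R_+$. Let $F'\subset M$ be a level surface for $K'$ with $\partial F'=\gamma'$, dividing $M$ into $A'\supset R'_-$ and $B'\supset R'_+$. The arc $a$ lies in $A\cap B'$. The following is the key step.

\begin{proposition}\label{proposition:key}
Assume that $\pi_1A$ and $\pi_1B'$ are free. Then, relative to its endpoints, $a$ is homotopic in $A$ to a path in $F$, or homotopic in $B'$ to a path in $F'$.
\end{proposition}

\begin{proof}
All homology in this proof has coefficients in $\D$. By Lemmas \ref{lemma:homology} and \ref{lemma:D}, the inclusions of $A,B,A',B'$ into $M$ are homology isomorphisms.

Isotope $F$ and $F'$ relative to their boundaries so that they meet transversely in two arcs and some essential circles. The circles are non-trivial in $\Gamma$, so they are acyclic. Each arc joins points of $\gamma\cap\gamma'$ of opposite signs, so it contains exactly one point of $q=\{q_1,q_2\}$. Hence
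\begin{equation}\label{eqn:intersection}
H_*(F\cap F',q)=0.
\end{equation}

Put $C=A\cap A'$ and $Z=B\cap B'$, and write $\fr$ for the frontier in $M$. Excision and the exact sequences of triples give
\[ H_i(A,C)\cong H_{i+1}(Z,\fr Z)\cong H_i(A',C),\qquad H_i(B',Z)\cong H_{i+1}(C,\fr C). \]
Each component of $Z$ or $C$ either meets $\partial M$ in a subsurface or contains a circle that is non-trivial in $\Gamma$. So $H_3(Z,\fr Z)=H_3(C,\fr C)=0$. Therefore $H_*(A,C)$ and $H_*(B',Z)$ are concentrated in degree one.

Now $\chi(\fr C)+\chi(\fr Z)=\chi(F)+\chi(F')=2(1-2g)$, and the remaining parts of $\partial C$ and $\partial Z$ are $R_-\cap R'_-$ and $R_+\cap R'_+$. Hence
\[ \chi(C)+\chi(Z)=(1-2g)+(2-2g)=\chi(A)+\chi(B')+1, \]
which means that
\[ \dim H_1(A,C)+\dim H_1(B',Z)=1. \]
The statement is symmetric under exchanging $(A,B,F)$ with $(B',A',F')$. So we may assume that
\begin{equation}\label{eqn:case}
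H_*(A,C)=H_*(A',C)=0,\qquad\dim H_2(C,\fr C)=1.
\end{equation}

We have $\fr C=P\cup P'$, where $P=F\cap A'$ and $P'=F'\cap A$. By (\ref{eqn:intersection}) and (\ref{eqn:case}), the kernel $\mathcal I$ of
\[ H_1(P,q)\oplus H_1(P',q)\cong H_1(\fr C,q)\longrightarrow H_1(C,q)\cong H_1(M,q) \]
has dimension at most one.

Since $c_0$ lifts to a loop, we can lift $a$ and $b$ to arcs $\hat a,\hat b\subset\widehat M$ with common endpoints $\hat q_1,\hat q_2$. By Lemma \ref{lemma:D}, $[\hat a]=[\hat b]$ in $H_1(M,q)$. By (\ref{eqn:case}) and excision, the pairs $(A'\cap B,P)$ and $(A\cap B',P')$ are acyclic. As $b\subset A'\cap B$ and $a\subset A\cap B'$, the class $[\hat b]$ comes from some $y\in H_1(P,q)$, and $[\hat a]$ comes from some $y'\in H_1(P',q)$. Then $(y,-y')\in\mathcal I$. Thus the boundary map of the first summand takes $\mathcal I$ onto the line
\[ L=\D\cdot(\hat q_2-\hat q_1)\subset H_0(q)=\D\hat q_1\oplus\D\hat q_2. \]

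We claim that $\hat q_1$ and $\hat q_2$ lie in the same component of $\widehat C$. The space $\mathcal I$ splits as a direct sum over the components of $C$, so $q_1$ and $q_2$ lie in the same component of $C$. Let $\widehat C_1$ be the component of $\widehat C$ containing $\hat q_1$, let $\Lambda$ be its stabilizer, and choose $z\in\Gamma$ with $z\hat q_2\in\widehat C_1$. The chain complexes that define $L$ are obtained by extension of scalars from the corresponding complexes of $\widehat C_1$ over $\D_\Lambda$. So $L$ is spanned by $u\hat q_1+v(z\hat q_2)$ for some $u,v\in\D_\Lambda$. Comparing the two generators of $L$ gives $z^{-1}=-u^{-1}v\in\D_\Lambda$. By (\ref{eqn:support}) we have $z\in\Lambda$, which proves the claim.

Hence there is a path $a'\subset C$ from $q_1$ to $q_2$ such that the loop $a'a^{-1}$ is trivial in $\Gamma$. This loop lies in $A$, and $\pi_1A$ injects into $\Gamma$, so $a$ is homotopic to $a'$. Finally $a\subset B'$ and $a'\subset A'$. In the amalgamated product $\pi_1M=\pi_1A'*_{\pi_1F'}\pi_1B'$, the two factors intersect in $\pi_1F'$. So $a$ is homotopic in $B'$ to a path in $F'$.
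\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
By \cite{st} we may assume that $g\geq1$. Suppose that the crossing change along $c$ is cosmetic. Let $M$ be a block, and assume first that $\pi_1M$ is not free. Then $M$ is a non-trivial layer for both $K$ and $K'$. Choose $F$ and $F'$ so that $A$ and $B'$ are prime. Proposition \ref{proposition:prime} applies to both $K$ and $K'$, so $\pi_1A$ and $\pi_1B'$ are free, and Proposition \ref{proposition:key} applies.

Suppose that $a$ is homotopic in $A$ to a path in $F$. Let $\Sigma\subset\partial A$ be the union of $F$ and a band in $R_-$ with core $a$. It contains a loop that is null-homotopic in $A$ and runs over the band once. The cut-and-paste proof of the loop theorem gives a compressing disk for $\Sigma$ whose boundary runs over the band at most once. Since $F$ is incompressible, it runs over the band exactly once. So there is an embedded disk in $A$ bounded by $a$ and an arc $a^*\subset F$.

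Sliding across this disk takes $c_0$ to the curve $a^*\cup b\subset\partial B$ and preserves the surface framing. Therefore, after an isotopy of $F$ in $M$, the layer $B$ is a block. In the other case of Proposition \ref{proposition:key}, the same argument for $K'$ shows that $A'$ is a block.

In both cases we have removed from $M$ a non-trivial layer disjoint from $c$. If this could be repeated forever, the exterior of $K\cup c$ would contain infinitely many disjoint, pairwise non-parallel essential surfaces. This exterior is irreducible because the crossing change is not nugatory, so Haken finiteness rules this out.

Hence there is a block $M$ with $\pi_1M$ free. For this block $\Gamma=\pi_1M$, so $c_0$ is null-homotopic in $M$. By Dehn's lemma $c_0$, and therefore $c$, bounds a disk in $E$. So the crossing change is nugatory, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:main}]
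(1) The surface given by Seifert's algorithm is free and has first Betti number $n-s+1$. For a homogeneous diagram this number equals $\deg\Delta_K(t)$ \cite{cro}.

(2) The complement of a Murasugi sum is a boundary connected sum of the complements of the summands, and its Seifert matrix is block triangular. So Murasugi sums of free non-singular surfaces are free and non-singular.

(3) If the complement of a minimum genus Seifert surface were not a handlebody, it would contain a closed incompressible surface, which would be essential in $E$.

(4) The standard surface of genus $g$ is free. Writing $p_i=2k_i+1$, its Seifert matrix is tridiagonal, with diagonal entries $k_i+k_{i+1}+1$ and off-diagonal pairs $k_{i+1},k_{i+1}+1$, up to sign. By induction its determinant is $\pm\bigl(\prod(k_i+1)-\prod k_i\bigr)$.
\end{proof}

\begin{thebibliography}{BFKP}

\bibitem[AZ]{az} I. Agol and Y. Zhang, \emph{Guts in sutured decompositions and the Thurston norm}, arXiv:2203.12095.

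\bibitem[BFKP]{bfkp} C. Balm, S. Friedl, E. Kalfagianni and M. Powell, \emph{Cosmetic crossings and Seifert matrices}, Comm. Anal. Geom. 20 (2012).

\bibitem[BK]{bk} C. Balm and E. Kalfagianni, \emph{Knots without cosmetic crossings}, Topology Appl. 207 (2016).

\bibitem[BG]{bg} S. Behrens and M. Golla, \emph{Heegaard Floer correction terms, with a twist}, Quantum Topol. 9 (2018).

\bibitem[COT]{cot} T. Cochran, K. Orr and P. Teichner, \emph{Knot concordance, Whitney towers and $L^2$-signatures}, Ann. of Math. 157 (2003).

\bibitem[Cr]{cro} P. Cromwell, \emph{Homogeneous links}, J. London Math. Soc. 39 (1989).

\bibitem[EL]{el} A. Eizenbud and A. Lichtman, \emph{On embedding of group rings of residually torsion free nilpotent groups into skew fields}, Trans. Amer. Math. Soc. 299 (1987).

\bibitem[GS]{gs} H. Goda and T. Sakasai, \emph{Homology cylinders and sutured manifolds for homologically fibered knots}, arXiv:0807.4034.

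\bibitem[He]{hem} J. Hempel, \emph{3-manifolds}, Ann. of Math. Studies 86, Princeton University Press, 1976.

\bibitem[It]{ito} T. Ito, \emph{Cosmetic crossing conjecture for genus one knots with non-trivial Alexander polynomial}, arXiv:2102.09116.

\bibitem[Je]{jen} S. Jennings, \emph{The group ring of a class of infinite nilpotent groups}, Canad. J. Math. 7 (1955).

\bibitem[Ka]{kal} E. Kalfagianni, \emph{Cosmetic crossing changes of fibered knots}, J. Reine Angew. Math. 669 (2012).

\bibitem[Ki]{ki} R. Kirby (ed.), \emph{Problems in low-dimensional topology}, in Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997.

\bibitem[Le]{lee} S.-J. Lee, \emph{Cosmetic crossings and the knot complement problem}, arXiv:2611.24532.

\bibitem[LM]{lm} T. Lidman and A. Moore, \emph{Cosmetic surgery in L-spaces and nugatory crossings}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem[ST]{st} M. Scharlemann and A. Thompson, \emph{Link genus and the Conway moves}, Comment. Math. Helv. 64 (1989).

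\bibitem[St]{sta} J. Stallings, \emph{Homology and central series of groups}, J. Algebra 2 (1965).

\bibitem[To]{tor} I. Torisu, \emph{On nugatory crossings for knots}, Topology Appl. 92 (1999).

\end{thebibliography}

\end{document}
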